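# Locality of the mod $p$ cohomology of Shimura curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be any finite extension of $\mathbf Q_p$. We prove that the representation of $\mathrm{GL}_2(K)$ on a non-Eisenstein Hecke eigenspace in the mod $p$ cohomology of a Shimura curve depends, up to multiplicity, only on the local Galois representation $\rho$. The only local hypothesis is that $\rho^{ss}$ is not a twist of $1\oplus1$ or $1\oplus\omega$. We give a local formula for the Kirillov model of this representation.

## 1. Introduction

Let $p$ be any prime, $k=\overline{\mathbf F}_p$, $F$ a totally real field and $v\mid p$. Put $K=F_v$, $n=[K:\mathbf Q_p]$ and $G=\mathrm{GL}_2(K)$. Let $D/F$ be a quaternion division algebra split at $v$ and at exactly one infinite place, with Shimura curves $X_U$. For a continuous irreducible $\bar r:\mathrm{Gal}_F\to\mathrm{GL}_2(k)$ put
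$$\boldsymbol\pi(\bar r)=\varinjlim_U\operatorname{Hom}_{\mathrm{Gal}_F}\bigl(\bar r,H^1(X_{U,\bar F},k)\bigr),\qquad \rho=\bar r|_{\mathrm{Gal}_K}.$$
The *locality question* [B2, Question 1.1] asks whether the $G$-representation $\pi=\boldsymbol\pi(\bar r)^{U^v}$ depends only on $\rho$, up to multiplicity.

**Previous results.** For $K=\mathbf Q_p$, locality comes from the work of Colmez [Co] and Emerton [Em]. In many cases $\pi$ is known to determine $\rho$ [BD, S2]. For $K$ unramified and $\rho$ generic, under global hypotheses, one knows:

- the diagram of $\pi$ [DL];
- its Gelfand–Kirillov dimension [B1];
- its multivariable $(\varphi,\mathcal O_K^\times)$-module ([B2], and Y. Wang; see [B4, §1]);
- that it has finite length [B3, Be].

The June 2026 paper [B4] proposes a candidate for the mirabolic restriction of the supersingular part of $\pi$ when $K$ is unramified quadratic. It records that locality was not known for a single $\pi$ with $K\ne\mathbf Q_p$.

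**Results.** Let $P=\left(\begin{smallmatrix}K^\times&K\\0&1\end{smallmatrix}\right)$, with unipotent radical $N\cong K$. Let $\omega$ be the mod $p$ cyclotomic character, also viewed as the character $a\mapsto N_{K/\mathbf Q_p}(a)|N_{K/\mathbf Q_p}(a)|_p$ of $K^\times=P/N$. For a representation $M$ of $P$, let $M(N)$ be the span of the vectors $bm-m$ with $b\in N$, and put $M^\flat=M(N)/M(N)^N$.

Let $Z_n$ be the perfectoid space of nonzero sections of $\mathcal O(n)$ on the Fargues–Fontaine curve of $K$, so that $Z_n/K^\times=\mathrm{Div}^n$. View $\rho$ as a local system on $\mathrm{Div}^1$. With $\nu:(\mathrm{Div}^1)^n\to\mathrm{Div}^n$ the sum map, put $\rho^{(n)}=(\nu_*\rho^{\boxtimes n})^{\mathfrak S_n}$. Define the purely local $P$-representation (see §6 for the action)
$$\mathrm{Kir}(\rho)=H^{n-1}_{\text{ét}}\bigl(Z_n,\ \rho^{(n)}\otimes_k\mathcal O/\mathcal O^{\circ\circ}\bigr)^\flat\otimes\omega .$$
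The centre of $G$ acts on $\boldsymbol\pi(\bar r)$ by a character $\zeta$ determined by $\det\rho$. Our sign convention for the Shimura datum is fixed in §4.

**Theorem A.** *Suppose that $\boldsymbol\pi(\bar r)\neq0$ and that $\rho^{ss}$ is not a twist of $1\oplus1$ or $1\oplus\omega$. There is a $G\times(D\otimes\mathbf A_F^{\infty,v})^\times$-equivariant isomorphism*
$$\boldsymbol\pi(\bar r)\cong\pi(\rho)\otimes_k M(\bar r),$$
*where $M(\bar r)$ is an admissible representation of $(D\otimes\mathbf A_F^{\infty,v})^\times$ and $\pi(\rho)$ depends only on $K$ and $\rho$. Namely, $\pi(\rho)$ is the unique admissible smooth representation of $G$ with central character $\zeta$ such that:*

1. *$\pi(\rho)(N)\cong\mathrm{Kir}(\rho)$ as representations of $P$;*
2. *in the category of smooth representations with central character $\zeta$, one has $\operatorname{Hom}(\eta,\pi(\rho))=\operatorname{Ext}^1(\eta,\pi(\rho))=0$ for all characters $\eta$.*

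Thus every $\boldsymbol\pi(\bar r)^{U^v}$, and every local factor cut out of $\boldsymbol\pi(\bar r)$ by types and Hecke operators away from $v$, is isomorphic to $\pi(\rho)^{\oplus d}$ for some $d$. If it is nonzero with multiplicity free $\mathrm{GL}_2(\mathcal O_K)$-socle, then $d=1$. This answers the locality question. The field $K$ may be ramified, and no Taylor–Wiles hypothesis is made.

**Theorem B.** *Suppose only that $\rho^{ss}$ is not a twist of $1\oplus1$. For small $U^v$ there are a $k$-vector space $M$ and a $P$-isomorphism $\pi^\flat\cong\mathrm{Kir}(\rho)\otimes_kM$, functorial for the maps between towers induced by $(D\otimes\mathbf A_F^{\infty,v})^\times$.*

We do not treat definite quaternion algebras or $p$-adic coefficients.

**Method.** The Fourier transform of completed cohomology along $N$ is a sheaf $\mathcal F$ on $\mathrm{Div}^n$. Remove from the infinite level curve the fibre over $\infty$ of the Hodge–Tate period map, and divide by $N$. The resulting space is independent of the untilt. It yields a sheaf $\mathcal G$ on divisors of degree $n+1$ with
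$$\mathcal G(x+\Delta)\cong\rho_x\otimes\mathcal F(\Delta)\quad\text{for }x\notin\Delta .$$
The left side is symmetric in all $n+1$ points. Together with an analysis of the diagonals, this forces $\mathcal F$ to be a multiple of $\rho^{(n)}$. We then invert the Fourier transform and apply Paškūnas' results [Pa].

The argument is modelled on Drinfeld's description of Whittaker sheaves [Dr]. The use of $\mathrm{Div}^n$ in this problem comes from [Fa, B2, B4]. We also use ideas from [AL] (Fourier transforms on Banach–Colmez spaces), [Ho] (the unipotent action on Igusa varieties) and [Lu] (perfectoid quotients of the Lubin–Tate tower).

## 2. Preliminaries

We use diamonds as in [S3]. All spaces and products are over $k$. The letter $C$ denotes a complete algebraically closed nonarchimedean field over $k$. Let $\varpi$ be a uniformizer of $K$, $q$ the residue cardinality and $W$ the Weil group.

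### 2.1. Geometry

Let $\mathbb B_d$ be the sheaf of sections of $\mathcal O(d)$ on the Fargues–Fontaine curve of $K$, and put $Z_d=\mathbb B_d\smallsetminus0$. We use the following facts from [FS, Ch. II] and [Fa].

- $\mathbb B_1$ is the perfectoid open unit disc with the Lubin–Tate group law, and $\varpi$ acts by $y\mapsto y^q$. For $t\in Z_1(S)$, the quotient $\mathbb B_{1,S}/Kt$ is an affine line over the untilt of $S$ defined by $t$.
- Let $L$ be the tilt of $\widehat{\overline K}$ and $\mathbb S=\operatorname{Spa}L$. The $W$-torsor $\mathbb S\to\mathrm{Div}^1$ lifts to a map $x\mapsto t_x\in Z_1$, with $t_{wx}=c(w)t_x$ for a surjection $c:W\to K^\times$. We write $x\sim x'$ if $x,x'$ have the same image in $\mathrm{Div}^1$.
- The map $\nu$ is proper and quasi-pro-étale. Its geometric fibres are the orderings of a divisor.
- The curve of $K$ is étale of degree $n$ over the curve of $\mathbf Q_p$, and $\mathcal O(1)$ pulls back to $\mathcal O(n)$. The sections of $\mathcal O(1)$ downstairs are the $\ell(y)=\log[y]$ with $y\in1+\mathcal O^{\circ\circ}$.

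Define $\langle\cdot\rangle:\mathbb B_n\to1+\mathcal O^{\circ\circ}$ by $\ell(\langle z\rangle)=\operatorname{Tr}z$. Then $\chi\mapsto(b\mapsto\langle b\chi\rangle)$ identifies $\mathbb B_n$ with the continuous characters $K\to1+\mathcal O^{\circ\circ}$.

### 2.2. Coefficients

Put $\bar{\mathcal O}=\mathcal O/\mathcal O^{\circ\circ}$, always formed with the characteristic $p$ structure sheaf. On an affinoid perfectoid $\operatorname{Spa}(A,A^+)$ it is acyclic with sections $A/A^{\circ\circ}$. It takes cofiltered limits of affinoids to colimits, so it is an étale sheaf.

A *module over $C$* is a torsion $\mathcal O_C$-module $M$ with $\mathfrak m_C\otimes M=M$. A *module on* a locally spatial diamond is a quasi-pro-étale sheaf of $\mathcal O^+$-modules which comes from an overconvergent étale sheaf and whose geometric stalks are modules in this sense. Since $\mathfrak m_C$ and extensions of valuation rings are flat, modules form an abelian category and $f^*=f^{-1}(-)\otimes\mathcal O^+$ is exact.

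The pullback $M_Y$ of a module over $C$ is called *constant*. Its sections on an affinoid perfectoid $Y$ are $M\otimes\mathcal O^+(Y)$.

**Density.** On a space étale over $\mathbb S^d_C$, a section of a constant module which vanishes off finitely many loci $x_i\sim x_j$ or $x_i\sim z$ is zero. Indeed, after enlarging $C$, a given point is a $C$-point. The section is constant near it, and every neighbourhood contains $C$-points off these loci.

**Cohomology.** Let $f:Y\to S$ with $S$ perfectoid. Suppose that, locally on $S$, the space $Y$ is a union of qcqs opens $j_r:Y_r\to Y$ with $\overline{Y_r}\subset Y_{r+1}$. Put $Rf_!=\varinjlim Rf_*j_{r!}j_r^*$. This is independent of the exhaustion, commutes with filtered colimits, and has stalks computed on geometric fibres [S3, §14]. We need three properties.

1. For $f$ qcqs, the $R^if_*\bar{\mathcal O}$ are modules and commute with base change. To see this, compute on a geometric fibre with a hypercover by affinoid perfectoids. Each term $A/A^{\circ\circ}$ is independent of $A^+$ and commutes with the flat base change $\mathcal O_C\to\mathcal O_{C'}$.

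2. If the fibres are smooth proper curves, or limits of towers of them, then $R^if_*\bar{\mathcal O}=R^if_*\mathbf F_p\otimes\bar{\mathcal O}$. This is the primitive comparison theorem [S1, Thm. 5.1].

3. Let $\Lambda=\mathcal O_S^+$, or $\Lambda=\mathcal O_C$ if $Y$ lies over $C$. Let $\mathcal A$ be an overconvergent étale sheaf on $S$ of torsion $\Lambda$-modules with $\Lambda^{\circ\circ}\otimes\mathcal A=\mathcal A$. Then
$$Rf_!(\mathcal A\otimes_\Lambda\mathcal O^+)=\mathcal A\otimes^{\mathbf L}_\Lambda Rf_!\bar{\mathcal O}[-1].\tag{1}$$
Indeed $\mathcal A\otimes\mathcal O^+=\mathcal A\otimes^{\mathbf L}\bar{\mathcal O}[-1]$, and on a geometric fibre $\mathcal A$ is constant with a two-term flat resolution.

### 2.3. The functors $h^i$

For a representation or sheaf $M$ with a smooth action of a finite-dimensional $\mathbf Q_p$-vector space $N$, put
$$h^i(M)=\varinjlim_{N_0}H^i(N_0,M).$$
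The limit is over increasing compact open subgroups, with corestriction as transition maps. This is a $\delta$-functor, and $N$ acts trivially on it.

For $N=K$ put $R=\bigcup k[[N_0]]$. Poincaré duality for $N_0\cong\mathbf Z_p^n$ gives, equivariantly for $K^\times$,
$$h^0(M)=\operatorname{Tor}_n^R(k,M)\otimes\omega^{-1}.\tag{2}$$
For $\chi\in\mathbb B_n(S)$, we write $M(\chi)$ for $M$ with the action of $b\in N$ multiplied by $\langle-b\chi\rangle$.

Suppose that $Y\to Y/N$ is an $N$-torsor over $S$, and that each $Y_r$ has compact open stabilizer $N_r$ and is disjoint from its other translates. For a sheaf $\mathcal A$ on $Y/N$, with structure map $\bar f$, there is a spectral sequence
$$h^a(R^bf_!\mathcal A)\Rightarrow R^{a+b}\bar f_!\mathcal A.\tag{3}$$
Indeed, the $Y_r/N_r$ exhaust $Y/N$. So the compactly supported cohomology of $Y/N$ is the limit of that of the $Y/N_0$ under traces, and (3) is the limit of the Hochschild–Serre spectral sequences.

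## 3. Two lemmas on perfectoid discs

Let $(T,\mathfrak m)$ be a complete noetherian local $k$-algebra. In a *torsion* $T$-module, every element is killed by a power of $\mathfrak m$.

**Lemma 3.1 (rigidity).** *Let $\Sigma\subset\mathrm{Div}^1(C)$ be finite. Let $U\subset\mathbb S^d_C$ be the locus where the $x_i$ have distinct images in $\mathrm{Div}^1\smallsetminus\Sigma$. Let $M_1,M_2$ be modules over $C$ with commuting linear actions of $T$ and $W^d$. Assume that they are $T$-torsion and that $W^d$ acts through a finite quotient on each $M_i[\mathfrak m^j]$. Then every $T$-linear equivariant map $M_{1,U}\to M_{2,U}$ is constant.*

*Proof.* It suffices to treat $d=1$, because any two geometric points of $U$ can be joined by changing one coordinate at a time.

Take an element of $M_1$ killed by $\mathfrak m^j$ and by $0\neq\mu\in\mathfrak m_C$. Its image $s$ is a section of the constant module $M=M_2[\mathfrak m^j,\mu]$. Replace $K$ by a finite extension whose Weil group acts trivially on both $M_i[\mathfrak m^j]$. Then $s$ descends to a $K^\times$-invariant section on the complement of finitely many $K$-lines in $Z_{1,C}$. Since $M_1=\mathfrak m_CM_1$, it suffices to show that $\epsilon s$ is constant for each $\epsilon\in\mathfrak m_C$.

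*The section $\epsilon s$ extends to $Z_{1,C}$.* Translate a missing point to $0$. In a suitable small disc $\mathbb D=\{|y|\le|\beta|\}$, the missing set is $\mathcal O_K\cdot y_1$ with $|y_1|<|\beta|$. On the boundary circle, $s$ is a finite sum $\sum m_i(y/\beta)^i$ with $i\in\mathbf Z[1/p]$. Subtract the terms with $i\ge0$, which extend to $\mathbb D$. For $\delta$ a negative power of $p$ and $l\geq1$, put
$$g=\prod_{a\in\mathcal O_K/\varpi^l}\Bigl(\frac{y-a\cdot y_1}{\beta}\Bigr)^{\delta/q^l}.$$
This is an integral polynomial of degree $\delta$ in fractional powers of $y/\beta$.

Since $|a\cdot y_1-a'\cdot y_1|=|y_1|^{q^{\mathrm{val}(a-a')}}$, we have $|g|\le(|y_1|^{l/2}/|\beta|)^\delta$ on $\mathcal O_K\cdot y_1$. For large $l$ this is less than $|\mu|$, so $gs$ extends by zero to $\mathbb D$. For small $\delta$, the boundary expansion of $gs$ has only negative exponents. Hence $gs=0$.

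At a point at distance $r>0$ from $\mathcal O_K\cdot y_1$ we have $|g|\ge(r/|\beta|)^\delta$, which tends to $1$ as $\delta\to0$. So $\epsilon s=0$ after the subtraction, as required. The extension is invariant by density.

*An invariant section on $Z_{1,C}$ is constant.* Let $J_\pm(r)$ be the finite sets of positive and negative exponents in its expansion on the circle $|y|=r$. Expanding on an annulus shows that $J_+(r)\subset J_+(r')$ and $J_-(r')\subset J_-(r)$ for $r<r'$. Invariance under $\varpi$ gives $J_\pm(r^{1/q})=qJ_\pm(r)$. Hence both sets are empty. ∎

A *$\mathbb B_1$-module* is a module $M$ over $C$ with linear actions of $\mathbb B_1(S)$ on $M_S$, functorial in $S/C$. For $t\in Z_1(S)$ and $\chi\in\mathbb B_n(S)$, let $M(t,\chi)$ be $M_S$ with $b\in N$ acting by $\langle-b\chi\rangle$ times the action of $bt$.

**Lemma 3.2.** *Let $M$ be a $\mathbb B_1$-module.*

*(a) All $h^i(M(t,\chi))$ vanish at points where $t$ does not divide $\chi$.*

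*(b) $h^0(M(t,\chi))=0$.*

*(c) Fix $\psi\in\mathbb B_{n-1}(C)$. There is a module $M'$ over $C$ with $h^1(M(t,t\psi))\cong M'_S\otimes\tau_t$, where $\tau_t=R^2(\mathbb B_{1,S}/Kt\to S)_!\mathbf F_p$ has rank one. This is functorial in $M$ and in the pair $(S,Kt)$.*

*Proof.* (a) We may take $S=\operatorname{Spa}C$. Then $H=h^i(M(t,\chi))$ is a $\mathbb B_1$-module on which $bt$ acts by $\langle b\chi\rangle$ for $b\in K$. Take $m\in H$, killed by $0\neq\mu\in\mathfrak m_C$.

As $t$ and $\chi$ have no common zero, the map $(z,z')\mapsto z\chi+tz'$ makes $\mathbb B_1\times\mathbb B_n$ a $K$-torsor over $\mathbb B_{n+1}$. The section $\langle z'\rangle(z\cdot m)$ descends. We obtain a section $\Phi$ of $H$ on $\mathbb B_{n+1,C}$ with
$$\Phi(0)=m,\qquad\Phi(\xi+tz')=\langle z'\rangle\Phi(\xi).$$

Fix $0\ne\beta\in\mathfrak m_C$. Let $x$ be the zero of $t$, and $x_0$ its image on the curve of $\mathbf Q_p$. Choose $\gamma\ne1$ such that $\ell(\gamma)$ vanishes at $x_0$ and $|\gamma-1|\le|\mu\beta|$. Write $\ell(\gamma)=ts$. Then $s$ vanishes at all points over $x_0$ except $x$.

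Choose $z\in\mathbb B_1(C)$ with $z(x)\ne0$, and put $\eta=\langle sz\rangle$. As $\operatorname{Tr}(sz)$ does not vanish at $x_0$, the point $\eta$ lies outside the closed set $\gamma^{\mathbf Q_p}$. Dividing $z$ by a large power of $p$, we arrange that $|\eta-\gamma^a|\ge|\beta|$ for all $a\in\mathbf Q_p$. On $\mathbb D=\{|y-1|\le|\beta|\}$, the section $f(y)=\Phi(\ell(y)z)\in H[\mu]\otimes\mathcal O^+(\mathbb D)$ satisfies
$$f(1)=m,\qquad f(\gamma y)=\eta f(y).$$

Write any $g\in\mathcal O^+(\mathbb D)$ as $g_0+\frac{y-1}{\beta}g_1$, where $g_0$ involves only the powers $(y-1)^i$ with $i<1$. Then $\beta g_0=\sum_{0\le a<1}\lambda_a(g)y^a$ with $\lambda_a(g)\in\mathcal O_C$. Since $\gamma y-1=\gamma(y-1)+(\gamma-1)$, we have
$$\lambda_a(g(\gamma y))\equiv\gamma^a\lambda_a(g)\pmod\mu,\qquad\beta g(1)=\sum_a\lambda_a(g).$$
Therefore $(\eta-\gamma^a)\lambda_a(f)=0$ for all $a$, and $\beta^2m=0$. As $\beta$ was arbitrary, $H=\mathfrak m_CH=0$.

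(b) Take $S=\operatorname{Spa}C$ and suppose that $t$ divides $\chi$. Choose $\psi\in\mathbb B_{n-1}(C)$ not divisible by $t$, and consider the family $\chi+y\psi$ with $y\in\mathbb B_1$. Let $\mathbb D$ be a closed disc about $0$ whose boundary circle $\partial\mathbb D$ misses $Kt$. By (a), $h^0(M\otimes\mathcal O^+(\partial\mathbb D))=0$. By left exactness, $h^0(M\otimes\mathcal O^+(\mathbb D))=0$. Now let $\mathbb D$ shrink to $0$.

(c) Twisting $M$ by the character $z\mapsto\langle-z\psi\rangle$ of $\mathbb B_1$, we may assume $\psi=0$. Let $f:\mathbb B_{1,S}\to S$ be the projection. Then $Rf_!M$ is concentrated in degree $1$, because closed discs and annuli are acyclic and restriction to a boundary annulus is injective. Put $\mathcal M=R^1f_!M$.

For the action of $Kt$ on $\mathcal M$ by translations alone, (3), (1) and primitive comparison for $\mathbf P^1$ give
$$h^1(\mathcal M)=M_S\otimes\tau_t,\qquad h^i(\mathcal M)=0\quad(i\neq1).$$
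All translations act trivially on this $h^1$.

Fix $t'\in Z_1(C)$. Let $(u,u')\in Kt\times Kt'$ act on $\mathcal M$ by $\phi(z)\mapsto u\cdot\phi(z+u+u')$. Taking cohomology first for $Kt'$ gives $h^2(\mathcal M)=h^1(M(t,0))\otimes\tau_{t'}$. The automorphism $\phi(z)\mapsto z\cdot\phi(z)$ turns the action into $\phi(z)\mapsto(-u')\cdot\phi(z+u+u')$. Taking cohomology first for $Kt$ now gives $h^2(\mathcal M)=h^1(M(t',0))\otimes\tau_t$. The terms involving $t'$ are constant, which proves (c). ∎

## 4. The symmetry coming from the Shimura curve

Fix a sufficiently small $U^v$. Let $X\to\mathbb S$ be the diamond $\varprojlim_{U_v}X_{U^vU_v}$ over $\widehat{\overline K}$. We use three known results.

**(G1) Galois structure** ([C2]; see [S2, §5]). Let $(T,\mathfrak m)$ be the universal deformation ring of $\bar r$ over $k$, with ramification allowed at a large finite set. Let $V$ be the universal deformation. The abstract Hecke algebra has dense image in $T$, and we also write $\mathfrak m$ for its corresponding maximal ideal. Then $H^i(X,k)_{\mathfrak m}=0$ for $i\neq1$, and
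$$H^1(X,k)_{\mathfrak m}=V\otimes_T\Pi,\qquad\pi=\Pi[\mathfrak m].$$
Here $\Pi$ is an admissible $G$-representation and a torsion $T$-module. The centre $K^\times$ acts through $T^\times$.

Let $K_0=\mathrm{GL}_2(\mathcal O_K)$. The profinite image of $K^\times K_0$ acts freely on the tower, and the localized cohomology of the associated local systems lies in degree $1$. So $\Pi$ is injective for that group, and in particular for every $N_0$.

**(G2) The Igusa stack** ([DHKZ, main theorem of §1.2], with the axioms of [Ki, Def. 5.4]). At infinite level, a Shimura variety of abelian type is the fibre product $\mathrm{Igs}\times_{\mathrm{Bun}}\mathrm{Gr}$, compatibly with Hecke actions and with Frobenius acting trivially on $\mathrm{Igs}$.

For our curve this says the following, after absorbing the other places above $p$ into the first factor. There is a v-sheaf $\mathcal I$, with an action of $(D\otimes\mathbf A_F^{\infty,v})^\times$ and an invariant family of rank two bundles $\mathcal E_i$. The points of $\varprojlim_UX_U$ over $x\in\mathbb S(S)$ are the pairs
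$$i\in\mathcal I(S),\qquad\alpha=(\alpha_1,\alpha_2):\mathcal E_i\hookrightarrow\mathcal O^2,$$
where the cokernel of $\alpha$ is a line bundle on the divisor of $t_x$. The group $G$ acts on $\alpha$, and the image of $\alpha$ defines the period map to $\mathbf P^1$.

The group $W$ acts by moving $x$ and fixing $(i,\alpha)$. This differs from the Galois action by powers of absolute Frobenius, so it induces the Galois action on étale cohomology. The space $X$ is the quotient by $U^v$.

We have chosen the sign of the Shimura datum for which $\mathcal E_i$ is a subsheaf of $\mathcal O^2$. The automorphism $g\mapsto g/\mathrm{Nrd}(g)$ exchanges the two sign conventions. It only twists $\pi$ by $\zeta^{-1}\circ\det$.

**(G3) The supersingular locus** ([C1], [SW]). The preimage $X^\Omega$ of $\mathbf P^1\smallsetminus\mathbf P^1(K)$ is the supersingular locus. By Carayol's Serre–Tate theorem, it is a finite disjoint union of infinite level Lubin–Tate towers, divided by a central subgroup that acts freely on their sets of components.

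On $Z_n$, with universal section $\chi$, define
$$\mathcal F=h^0\bigl(\Pi\otimes_k\bar{\mathcal O}(\chi)\bigr).$$
This module is $K^\times$-equivariant, where $\mathrm{diag}(a,1)$ acts on $\Pi$ and sends $\chi$ to $a^{-1}\chi$. We also write $\mathcal F$ for its pullback to $\mathbb S^n$ along $\chi=t_{x_1}\cdots t_{x_n}$.

**Proposition 4.1.** *There are a $W^{n+1}\rtimes\mathfrak S_{n+1}$-equivariant module $\mathcal G$ on $\mathbb S^{n+1}$, with a commuting action of $T$, and a $T$-linear $W^{n+1}\rtimes\mathfrak S_n$-equivariant injection*
$$\iota:\mathcal G(x_0,\dots,x_n)\hookrightarrow V\otimes_T\mathcal F(x_1,\dots,x_n),$$
*where the zeroth copy of $W$ acts on $V$. They have the following properties.*

*(a) A permutation fixing a geometric point acts trivially on the stalk of $\mathcal G$ there.*

*(b) The map $\iota$ is bijective wherever $x_0\not\sim x_i$ for all $i\ge1$.*

*(c) Fix $x_2,\dots,x_n\in\mathbb S(C)$. Along $x_0=x_1\in\mathbb S_C$, the cokernel of $\iota$ is a constant module. The diagonal copy of $W$ acts on it by a character $\delta:W\to T^\times$ independent of $x_2,\dots,x_n$.*

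*Proof.* Put $t=t_{x_0}$, $\chi=t_{x_1}\cdots t_{x_n}$ and $\xi=t\chi$. Pull $X$ back to $S=\mathbb S^{n+1}$ along $x_0$. Let $X^\circ$ and $X^\infty$ be the preimages of $\mathbf A^1$ and $\infty$.

*Step 1: two spaces independent of the untilt.* Let $\mathcal Y$ be the quotient by $U^v$ of the sheaf of points $i\in\mathcal I$ equipped with an exact sequence
$$0\to\mathcal O(-1)\xrightarrow{\,j\,}\mathcal E_i\to\mathcal O\to0 .$$
On $X^\circ$ the map $\alpha_2$ is surjective, and the equation $\alpha_1j=t$ identifies its kernel with $\mathcal O(-1)$. Conversely, the extensions $\alpha_1$ of $t$ to $\mathcal E_i$ form a torsor under $H^0(\mathcal O)=K$, since $H^1(\mathcal O)$ vanishes pro-étale locally. Thus
$$X^\circ/N=\mathcal Y\times S .$$

Let $I$ be the quotient by $U^v$ of the sheaf of pairs $(i,\beta)$ with $\beta:\mathcal E_i\cong\mathcal O\oplus\mathcal O(-1)$. The formula $\alpha=(\beta_1,t\beta_2)$ gives $X^\infty=I\times S$. The group $\mathbb B_1$ acts on $I$ by $\beta_1\mapsto\beta_1+z\beta_2$, and $b\in N$ acts as $bt$.

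*Step 2: definition of $\mathcal G$.* The extensions of $\xi:\mathcal O(-1)\to\mathcal O(n)$ to $\mathcal E_i$ form a $\mathbb B_n$-torsor on $\mathcal Y\times S$. On $X^\circ$ it has the section $\chi\alpha_1$, which $b\in N$ translates by $b\chi$. Twist $\bar{\mathcal O}$ by this torsor through $\langle\cdot\rangle$, with the sign for which the resulting module $\bar{\mathcal O}_\xi$ pulls back to $\bar{\mathcal O}(\chi)$ on $X^\circ$. Define
$$\mathcal G^i=\bigl(R^i(\mathcal Y\times S\to S)_!\,\bar{\mathcal O}_\xi\bigr)_{\mathfrak m},\qquad\mathcal G=\mathcal G^1 .$$

This definition involves only the product $\xi$. That gives the action of $\mathfrak S_{n+1}$, commuting with Hecke operators, and (a). An element $w$ in any factor of $W^{n+1}$ acts by $(j,\xi)\mapsto(c(w)j,c(w)\xi)$.

Lift this action to $X$ as follows. The zeroth factor fixes $\alpha$, and the others replace $\alpha_1$ by $c(w)^{-1}\alpha_1$. These lifts preserve $\chi\alpha_1$, and they induce the given actions on $V$ and $\mathcal F$.

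*Step 3: $\mathcal G^2=0$.* It suffices to show that $H^2_c(X^\circ/N_0,\bar{\mathcal O}_\xi)_{\mathfrak m}=0$ on each geometric fibre.

The Lubin–Tate tower classifies modifications $\alpha:\mathcal O(-1/2)\to\mathcal O^2$. As in Step 1, $\alpha\mapsto\alpha_2$ makes it a $P$-torsor over the nonzero sections of $\mathcal O(1/2)$, which form a punctured perfectoid disc. By (G3), the completed residue fields of $X^\Omega/N_0$ are therefore perfectoid. By almost purity, they have no higher Galois cohomology with coefficients in $\bar{\mathcal O}_\xi$. The spectral space $|X/N_0|$ has dimension at most one, hence cohomological dimension at most one. So $H^2_c(X^\Omega/N_0,\bar{\mathcal O}_\xi)=0$.

The complement of $X^\Omega/N_0$ in $X^\circ/N_0$ is a disjoint union of copies of the fibre $X^0$ over $0\in\mathbf P^1$. As a limit of curves, $X$ has étale cohomological dimension at most two. So $H^2(X^0,\bar{\mathcal O})_{\mathfrak m}$ is a quotient of $H^2(X,\bar{\mathcal O})_{\mathfrak m}=0$. Excision finishes this step.

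*Step 4: the exact sequence.* Put
$$\mathcal Q=(R^1(X^\circ\to S)_!\bar{\mathcal O})_{\mathfrak m},\qquad\mathcal V^i=(R^i(X^\infty\to S)_*\bar{\mathcal O})_{\mathfrak m}.$$
By (G1) and primitive comparison, $X^\circ$ has no localized compactly supported cohomology in degree $0$, and there is an exact sequence
$$0\to\mathcal V^0\to\mathcal Q\to V\otimes_T\Pi\otimes_k\bar{\mathcal O}\to\mathcal V^1 .$$
Apply (3), exhausting $X^\circ$ by preimages of closed discs. We get $h^0(\mathcal Q(\chi))=\mathcal G$. Also $h^1(\mathcal Q(\chi))$ is a subquotient of $\mathcal G^2=0$.

After base change to any $C$, the sheaf $\mathcal V^i$ comes from the $\mathbb B_1$-module $H^i(I_C,\bar{\mathcal O})_{\mathfrak m}$. Lemma 3.2(b) gives $h^0(\mathcal V^i(\chi))=0$. We obtain an exact sequence
$$0\to\mathcal G\xrightarrow{\ \iota\ }V\otimes_T\mathcal F\to h^1(\mathcal V^0(\chi))\to0 .$$
It is Hecke equivariant, so $T$ acts on all its terms. Lemma 3.2(a) gives (b).

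For (c), apply Lemma 3.2(c) with $\psi=t_{x_2}\cdots t_{x_n}$. The element $(w,w)$ divides $\alpha_1$ by $c(w)$ and multiplies $t$ by $c(w)$. So it acts on $I$ by $\beta\mapsto c(w)^{-1}\beta$, that is, by a central element of $G$. Thus $\delta$ is the product of a character coming from the centre and the character of $\tau_t$. ∎

## 5. Determination of $\mathcal F$

From now on assume that $\rho^{ss}$ is not a twist of $1\oplus1$. Then some $g\in W$ has distinct eigenvalues on $\rho$. By Hensel's lemma, $V$ has a basis $e_1,e_2$ with $ge_i=\lambda_ie_i$ and $\lambda_1-\lambda_2\in T^\times$. Tensor products with $V$ are over $T$.

For a torsion $T$-module $E$, put
$$V^{(n)}(E)=\bigl(\nu_*(V^{\boxtimes n}\otimes E)\bigr)^{\mathfrak S_n}.$$
This is an overconvergent étale sheaf on $\mathrm{Div}^n$. Its stalk at $\sum d_ix_i$ is $(V^{\otimes n}\otimes E)^{\prod\mathfrak S_{d_i}}$. Since $V^{\otimes n}$ is a permutation module, the functor $V^{(n)}$ is exact for every $p$.

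**Theorem 5.1.** *There are a $T$-torsion module $E$ over $L$ and a $T$-linear $K^\times$-equivariant isomorphism on $Z_n\times\operatorname{Spa}L$,*
$$\mathcal F_L\cong V^{(n)}(E)\otimes_{\mathcal O_L}\mathcal O^+ .$$

*Proof.* We work on $\mathbb S^n_L$ and $\mathbb S^{n+1}_L$. Call a point *generic* if its coordinates are pairwise inequivalent.

*Step 1: $\mathcal F$ embeds in a constant module.* If $z\not\sim x_1,\dots,x_n$, Proposition 4.1 gives
$$V\otimes\mathcal F(x_1,x_2,\dots)\cong\mathcal G(z,x_1,x_2,\dots)\cong\mathcal G(x_1,z,x_2,\dots)\hookrightarrow V\otimes\mathcal F(z,x_2,\dots).$$
Fix a generic $\mathbf z\in\mathbb S(L)^n$ and repeat this $n$ times. On the open set where no $x_i$ is equivalent to any $z_j$, we get a $W^n$-equivariant injection
$$\mathcal F^{\oplus2^n}\hookrightarrow V^{\boxtimes n}\otimes\mathcal F(\mathbf z),$$
which is bijective at generic points. Its target is constant.

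By Lemma 3.1, projection to the first summand is a constant idempotent of the target. Let $M$ be its image. By density, we get an injection $\theta$ of $\mathcal F$ into the constant module $M$, bijective at generic points.

As $\mathbf z$ varies, these open sets cover $\mathbb S^n_L$. By Lemma 3.1 and density, the pairs $(M,\theta)$ are uniquely isomorphic on overlaps, so they glue. For the same reason, $\mathfrak S_n$ acts on $M$ and $\mathfrak S_{n+1}$ acts on $M'=V\otimes M$, making $\theta$ and $(1\otimes\theta)\iota:\mathcal G\hookrightarrow M'$ equivariant.

*Step 2: $M=V^{\boxtimes n}\otimes E$.* By symmetry, the copy of $g$ in each factor of $W^{n+1}$ satisfies $(g-\lambda_1)(g-\lambda_2)=0$ on $M'$. Let $M'=\bigoplus M'_a$, with $a\in\{1,2\}^{n+1}$, be the decomposition into joint eigenspaces. We may assume $M\ne0$.

Fix pairwise inequivalent $x_2,\dots,x_n$. For $x$ inequivalent to all of them, the cokernel map of $\iota$ at $(x,x,x_2,\dots)$ is a map out of $M'$. It is constant, by Proposition 4.1(c) and Lemma 3.1. By Proposition 4.1(a), the transposition $(01)$ fixes its kernel pointwise.

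If $a_0\ne a_1$, then $(01)$ moves $M'_a$ to another summand, so $M'_a$ injects into the cokernel. Some such $M'_a$ is nonzero. Hence $\delta(g)\equiv\lambda_1\lambda_2\pmod{\mathfrak m}$, and
$$\delta(g)-\lambda_i^2\in T^\times\qquad(i=1,2).\tag{4}$$
So $M'_a$ lies in the kernel when $a_0=a_1$. In particular, *$(01)$ acts trivially on $M'_a$ when $a_0=a_1$.*

Let $\operatorname{End}_T(V)$ act on the factor $V$ of $M'$. Conjugating by permutations gives actions $A\mapsto A^{(i)}$ for $0\le i\le n$. We claim that they commute with each other.

Each action commutes with the idempotents of the others, since these are polynomials in the copies of $g$. Let $A$ be the matrix unit $e_2\mapsto e_1$. Both $A^{(0)}A^{(1)}$ and $A^{(1)}A^{(0)}$ map the part $a_0=a_1=2$ to the part $a_0=a_1=1$, and vanish elsewhere. They are conjugate under $(01)$, which is trivial on both parts. So they are equal. The opposite matrix unit is the inverse of $A$ between the images of the two idempotents, and the claim follows.

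By Morita equivalence, $M'=V^{\boxtimes(n+1)}\otimes E$ with $E=M'_{(1,\dots,1)}$. The group $\mathfrak S_{n+1}$ permutes the factors and is trivial on $E$. Consequently $M=V^{\boxtimes n}\otimes E$.

*Step 3: the diagonals.* Consider tuples $\mathbf y$ of $C$-points whose equivalent entries are equal; by equivariance these suffice. For a tuple of length $d$, let $\Gamma(\mathbf y)\subset V^{\otimes d}\otimes E_C$ be the invariants under the permutations fixing $\mathbf y$. Since $\mathcal F$ comes from $Z_n$, we have $\mathcal F(\mathbf y)\subset\Gamma(\mathbf y)$. We prove equality by descending induction on the number of distinct entries. The generic case is done.

Write $\mathbf y=(y,y,\mathbf u)$ and put $Y=\Gamma(\mathbf u)$. Choose $z$ inequivalent to all entries of $\mathbf y$. As $x$ varies, consider the surjection
$$\kappa:V\otimes\mathcal F(x,z,\mathbf u)\to\operatorname{coker}\iota,\qquad\ker\kappa=\mathcal G(x,x,z,\mathbf u).$$
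Its source is contained in $V^{\otimes3}\otimes Y$. By induction, equality holds when $x\not\sim z,\mathbf u$. By Lemma 3.1 and density, $\kappa$ is *for every $x$* the restriction of one constant equivariant map $\kappa_0$ on $V^{\otimes3}\otimes Y$.

For $x\not\sim z,\mathbf u$, apply Proposition 4.1(b) in the variable $z$:
$$\ker\kappa_0=\mathcal F(x,x,\mathbf u)\otimes V .$$
Since $z$ can also be varied, the submodule $A=\mathcal F(x,x,\mathbf u)\subset V^{\otimes2}\otimes Y$ is the same for all $x\not\sim\mathbf u$. It consists of symmetric tensors, and by (4) it contains $e_1e_1Y$ and $e_2e_2Y$. Thus
$$A=e_1e_1Y\oplus e_2e_2Y\oplus(e_1e_2+e_2e_1)Y'$$
for some submodule $Y'\subset Y$.

Now take $x=z$. The source of $\kappa$ is $V\otimes A$, so surjectivity gives
$$V\otimes A+A\otimes V=V^{\otimes3}\otimes Y.$$
On the left, the coefficient of $e_1e_2e_1$ always lies in $Y'$. Hence $Y'=Y$, and $A$ is the module of all symmetric tensors.

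Finally take $x=y$. The induction hypothesis applies to $(y,z,\mathbf u)$, so
$$\mathcal F(y,y,\mathbf u)\otimes V=\mathcal G(y,y,z,\mathbf u)=\bigl(V\otimes\Gamma(y,z,\mathbf u)\bigr)\cap(A\otimes V)=\Gamma(y,y,\mathbf u)\otimes V .$$
This completes the induction.

*Step 4: descent.* The equivariant map $\theta$ descends to the base change to $L$ of $Z_n\times_{\mathrm{Div}^n}(\mathrm{Div}^1)^n$. By adjunction it gives a map $\mathcal F_L\to V^{(n)}(E)\otimes_{\mathcal O_L}\mathcal O^+$. By Step 3, this is bijective on stalks. ∎

A map of towers away from $v$ induces compatible maps on $\Pi$, $\mathcal F$ and $\mathcal G$, using the same $T$ for both towers. By Lemma 3.1 and density, it induces a unique compatible map on $E$. So Theorem 5.1 is functorial for these maps.

## 6. Fourier inversion and proof of Theorem B

Write $Z=Z_n$ and $\bar L=L/\mathfrak m_L$. The group $P$ acts on the cohomology of a $K^\times$-equivariant $\mathcal O^+$-module on $Z$. The element $\mathrm{diag}(a,1)$ acts through $\chi\mapsto a^{-1}\chi$, and $b\in N$ acts as multiplication by $\langle b\chi\rangle$.

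Call a $P$-representation *negligible* if $N$ acts trivially. Since $N$ is $p$-divisible, these form a Serre subcategory closed under direct limits. It follows that $M(N)(N)=M(N)$ for every $M$. It also follows that a map with negligible kernel and cokernel becomes an isomorphism after applying $\flat$. Call such a map an *equivalence*.

**Lemma 6.1.** *For $\mathrm{pr}:Z\times\operatorname{Spa}L\to Z$, there is a canonical isomorphism $R\,\mathrm{pr}_!\bar{\mathcal O}=\bar{\mathcal O}\otimes_k\bar L[-1]$.*

*Proof.* Choose pseudo-uniformizers $a$, locally on $Z$, and $u\in L$. The function $\log|u|/\log|a|$ takes values in $(0,\infty)$. Pull back the generator of $H^1_c((0,\infty),\mathbf F_p)$ to a class $o$, which is independent of the choices.

Send $f\otimes l\in\mathcal O_Z\otimes_kL$ to $fl\cdot o$. If $f$ or $l$ is topologically nilpotent, then $fl$ vanishes in $\bar{\mathcal O}$ near one end of the interval. So we obtain a map $\bar{\mathcal O}\otimes_k\bar L\to R^1\mathrm{pr}_!\bar{\mathcal O}$.

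To prove the lemma we may work over a geometric point $\operatorname{Spa}C$. By passage to the limit over finite extensions, we may replace $L$ by $k((u^{1/p^\infty}))$. The fibre is then a punctured perfectoid disc. Closed annuli are acyclic, so we must compute
$$R\Gamma_c\Bigl((0,\infty),\ \bigoplus_{i\in\mathbf Z[1/p]}(\underline C/\mathcal J_i)u^i\Bigr),$$
where $\mathcal J_i$ is the subsheaf of those $f\in C$ with $|fu^i|<1$. For a given $f$, this inequality holds on an open interval, which is nonempty exactly when $i>0$ or $f\in\mathfrak m_C$. Thus $R\Gamma_c(\mathcal J_i)$ is $C[-1]$ for $i>0$, and $\mathfrak m_C[-1]$ otherwise. The result is $\bigoplus_{i\le0}(C/\mathfrak m_C)u^i[-1]$, as required. ∎

Apply $R^1\mathrm{pr}_!$ to Theorem 5.1. Use (1) with $\Lambda=\mathcal O_Z^+$ on the left and $\Lambda=\mathcal O_L$ on the right. We obtain
$$\mathcal F\otimes_k\bar L\cong V^{(n)}(E)\otimes_k\bar{\mathcal O}\quad\text{on }Z.\tag{5}$$
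This is $K^\times$-equivariant and linear over $T$, $\mathcal O_L$ and $\mathcal O_Z^+$.

**Lemma 6.2.** *The representation $H^i(Z,\mathcal F)$ is negligible for $i\ne n-1$. There is a natural equivalence $H^{n-1}(Z,\mathcal F)\to\Pi\otimes\omega^{-1}$.*

*Proof.* Choose a $\mathbf Z_p$-basis $(b_i)$ of $\mathcal O_K$ and put $X_i=\langle b_i\chi\rangle-1$. Then $R=\bigcup_jk[[X_1^{1/p^j},\dots,X_n^{1/p^j}]]$. The affinoid perfectoids $U_i=\{|X_j|\le|X_i|\ne0\text{ for all }j\}$ cover $Z$.

The sections of $\bar{\mathcal O}$ on $\bigcap_{i\in J}U_i$ have as basis the monomials $X^a$ with $a\in\mathbf Z[1/p]^n$, $\sum a_j\le0$, and $a_j\ge0$ for $j\notin J$. Compute the Čech complex one monomial at a time, as for projective space. Only the constants in degree $0$, and the monomials with all $a_j<0$ in degree $n-1$, contribute. The latter give the local cohomology module $H^n_{(X)}(R)$. This identification comes from the morphism $Z\to\operatorname{Spec}R\smallsetminus V(X)$, so it is $P$-equivariant.

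For each $N_0$, the injective representation $\Pi$ is a direct sum of copies of $C^\infty(N_0,k)$. So $(\Pi\otimes-)^{N_0}$ is exact and commutes with cohomology on the qcqs space $Z$. Passing to the limit and using (2), we get
$$H^i(Z,\mathcal F)=\operatorname{Tor}_n^R\bigl(\Pi,H^i(Z,\bar{\mathcal O})\bigr)\otimes\omega^{-1},$$
and this functor of $H^i(Z,\bar{\mathcal O})$ is exact on smooth modules. The constants contribute a negligible representation. Finally $\operatorname{Tor}_n^R(\Pi,H^n_{(X)}(R))=\Pi$, because $\Pi$ is $(X)$-power torsion. ∎

*Proof of Theorem B.* For a torsion $T$-module $E'$, put
$$\mathcal K^i(E')=H^i\bigl(Z,V^{(n)}(E')\otimes_k\bar{\mathcal O}\bigr)\otimes\omega .$$
This is a $\delta$-functor commuting with direct limits. By (5) and Lemma 6.2, $\mathcal K^i(E)$ is negligible for $i\ne n-1$, and there is an equivalence $\mathcal K^{n-1}(E)\to\Pi\otimes_k\bar L$. If $E=0$, take $M=0$. Otherwise $E$ contains a copy of $T/\mathfrak m=k$.

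We claim that $\mathcal K^i(E')$ is negligible for all $E'$ and all $i<n-1$. Suppose this holds for $i-1$. Then $\mathcal K^i$ is left exact modulo negligible objects, so $\mathcal K^i(k)$ is negligible because $\mathcal K^i(E)$ is. Dévissage and direct limits give the claim for $i$.

Hence $\mathcal K^{n-1}$ is left exact modulo negligible objects. Taking $\mathfrak m$-torsion, we obtain an equivalence $\mathcal K^{n-1}(E[\mathfrak m])\to\pi\otimes_k\bar L$. Since $V^{(n)}(E[\mathfrak m])=\rho^{(n)}\otimes_kE[\mathfrak m]$, applying $\flat$ gives an $\mathcal O_L[P]$-linear isomorphism
$$\mathrm{Kir}(\rho)\otimes_kE[\mathfrak m]\cong\pi^\flat\otimes_k\bar L.\tag{6}$$

For an $\mathcal O_L$-module $A$, put $\operatorname{red}(A)=\operatorname{Hom}_{\mathcal O_L}(\bar L,A)\otimes_{\mathcal O_L}k$. As $\operatorname{End}(\bar L)=\mathcal O_L$, we have $\operatorname{red}(\bar L)=k$. Moreover, $\operatorname{red}$ commutes with direct sums. Indeed, all but finitely many components of a map $\bar L\to\bigoplus A_i$ kill $u^{-1}$, and the sum of those components is divisible by $u$.

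Applying $\operatorname{red}$ to (6) proves the theorem with $M=\operatorname{red}(E[\mathfrak m])$. Every step is functorial for maps of towers. ∎

## 7. From $P$ to $G$: proof of Theorem A

In this section, representations of $G$ are smooth with central character $\zeta$. Admissible ones form an abelian category and are artinian. An $N$-fixed vector in a smooth representation is fixed by $\mathrm{SL}_2(K)$.

We use the following form of [Pa, Thms. 1.1 and 5.4]. Let $\sigma$ be irreducible and infinite-dimensional. Then $\sigma(N)$ is an irreducible $P$-representation. If $\tau$ is a smooth $G$-representation with $\tau^N=0$, every $P$-map $\sigma(N)\to\tau$ extends to a $G$-map $\sigma\to\tau$. (For a twist of Steinberg, [Pa] extends the map to the reducible principal series, and $\tau^N=0$ makes it factor through $\sigma$.)

**Lemma 7.1.** *Let $\tau$ be admissible, and let $M\subset\tau$ be a $P$-subrepresentation with $M(N)=M$. Then $M=\tau'(N)$ for a $G$-subrepresentation $\tau'$.*

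*Proof.* Let $\tau'$ be the largest $G$-subrepresentation with $\tau'(N)\subset M$. If a $G$-subrepresentation $\tau''$ satisfies $\tau''(N)\subset M+\tau'$, then applying $(N)$ again shows that $\tau''\subset\tau'$. In particular, $\bar\tau=\tau/\tau'$ has no $N$-invariants.

Suppose that the image $\bar M$ of $M$ in $\bar\tau$ is nonzero. Choose a $G$-subrepresentation $\tau_1\subset\bar\tau$ minimal among those meeting $\bar M$ nontrivially. It is generated by one vector, so it has an irreducible quotient $\sigma$. By minimality, $\bar M\cap\tau_1$ embeds in $\sigma$. It has no $N$-invariants, so $\sigma$ is infinite-dimensional and the image contains $\sigma(N)$.

The resulting map $\sigma(N)\to\bar M$ extends to an embedding $\sigma\to\bar\tau$. Its preimage $\tau''\supsetneq\tau'$ satisfies $\tau''(N)\subset M+\tau'$, a contradiction. So $M\subset\tau'$, and $M=\tau'(N)$. ∎

**Proposition 7.2.** *If $\pi_1,\pi_2$ are admissible and satisfy condition 2 of Theorem A, then restriction is a bijection*
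$$\operatorname{Hom}_G(\pi_1,\pi_2)\to\operatorname{Hom}_P(\pi_1(N),\pi_2(N)).$$

*Proof.* An admissible representation on which $N$ acts trivially is finite-dimensional and is a successive extension of characters. So $\pi_i^N=0$, which gives injectivity.

For surjectivity, apply Lemma 7.1 to the graph of a $P$-map. We get $\tau'\subset\pi_1\oplus\pi_2$ such that $\tau'(N)$ is this graph. The projection $\tau'\to\pi_1$ has negligible kernel and cokernel. The kernel is zero because $\pi_2^N=0$. The cokernel is a successive extension of characters, so $\tau'\to\pi_2$ extends to $\pi_1$ by the vanishing of $\operatorname{Ext}^1$. ∎

**Lemma 7.3.** *If $\rho^{ss}$ is not a twist of $1\oplus\omega$, then $\pi$ satisfies condition 2 of Theorem A.*

*Proof.* Let $\Pi_\zeta\subset\Pi$ be the $\zeta$-eigenspace of the centre. Generators of $\mathfrak m$ embed $\Pi_\zeta/\pi$ in a finite sum of copies of $\Pi_\zeta$. So it suffices to prove the condition for $\Pi_\zeta$. Put $\tau=\Pi_\zeta\otimes\eta^{-1}$. By (G1), this representation of $\mathrm{PGL}_2(K)$ is injective for $\mathrm{PGL}_2(\mathcal O_K)$. Put
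$$w=\begin{pmatrix}0&1\\\varpi&0\end{pmatrix},\qquad U=\sum_{\lambda\in\mathbf F_q}\begin{pmatrix}\varpi&[\lambda]\\0&1\end{pmatrix}.$$
On $K_0$-invariants, $Uw=q=0$, and the spherical Hecke operator is $T_v=U+w$.

Neither $U$ on the Iwahori invariants of $\tau$, nor $T_v$ on $\tau^{K_0}$, has eigenvalue $1$. Otherwise the Deligne–Serre lemma gives a Hilbert eigenform of parallel weight two lifting $\bar r$, with the following property. After twisting its $v$-component by the Teichmüller lift of $\eta^{-1}$, it has an Iwahori-fixed $U$-eigenvector, and both the eigenvalue and the central character reduce to $1$. Such a form is ordinary at $v$ up to twist. The description of its local Galois representation [Wi, Sa] makes $\rho^{ss}$ a twist of $1\oplus\omega$.

A $G$-fixed vector has $T_v$-eigenvalue $q+1=1$, so $\tau^G=0$. In an extension $0\to\tau\to\tau'\to k\to0$, injectivity gives a $K_0$-fixed lift $e$ of $1$. Since $T_v-1$ is invertible on $\tau^{K_0}$, we can arrange $T_ve=e$. Then $f=e-we=Ue$ lies in $\tau$, is Iwahori-fixed, and satisfies $Uf=f$. So $f=0$. Thus $e$ is fixed by $K_0$ and $w$, hence by $G$, and the extension splits. ∎

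*Proof of Theorem A.* Take a small $U^v$ with $\pi\ne0$. By Lemma 7.3, $\pi^\flat=\pi(N)\ne0$. By Theorem B,
$$\pi(N)\cong\mathrm{Kir}(\rho)\otimes_kM .$$
By Proposition 7.2, the action of $\operatorname{End}_k(M)$ extends to $\pi$ and commutes with $G$. An admissible representation has no infinite family of nonzero orthogonal idempotents, since each summand has nonzero invariants under a fixed open pro-$p$ subgroup. So $M$ is finite-dimensional, and $\pi\cong\pi(\rho)\otimes M$ for a direct summand $\pi(\rho)$ satisfying conditions 1 and 2.

By Proposition 7.2, the representation $\pi(\rho)$, together with its identification $\pi(\rho)(N)\cong\mathrm{Kir}(\rho)$, is unique up to unique isomorphism. It therefore depends only on $K$ and $\rho$. The same proposition shows that the isomorphisms $\pi\cong\pi(\rho)\otimes M$ inherit the functoriality of Theorem B.

Passing to the limit over $U^v$ gives $\boldsymbol\pi(\bar r)\cong\pi(\rho)\otimes M(\bar r)$. Each $\boldsymbol\pi(\bar r)^{U^v}$ is an admissible representation of $G$, so each $M(\bar r)^{U^v}$ is finite-dimensional. ∎
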